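\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\S{\mathbb{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[Quasiconformal parametrizability]{Quasiconformal parametrizability of almost smooth $3$-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
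\keywords{quasiconformal gauge, quasisymmetric parametrization, modulus of discs, Semmes space}
\subjclass[2020]{30L10 (30C65, 57K30)}

\begin{abstract}
We characterize the quasispheres among the Ahlfors $3$-regular, linearly locally contractible metric $3$-spheres that have bounded geometry off a uniformly disconnected set. Such a sphere is quasiconformally equivalent to $\S^3$ if and only if its loops are spanned, at all scales, by families of discs of definite conformal modulus. For these spaces, therefore, the obstruction discovered by Semmes is the only one. For self-similar Semmes spaces the condition reduces to a count of intersections at one finite stage.
\end{abstract}

\maketitle

\section{Introduction}

A metric space $X$ is a \emph{quasisphere} if there is a quasisymmetric homeomorphism $X\to\S^n$. To describe the quasisymmetric gauge of $\S^n$ is to recognize quasispheres by intrinsic properties. If $X$ is an Ahlfors $n$-regular and linearly locally contractible (LLC) $n$-sphere, $n\ge2$, then quasiconformal homeomorphisms $X\to\S^n$ are quasisymmetric \cite{HK,Se2}. For such spaces the problem is thus also that of describing the quasiconformal gauge. The terminology is recalled in Section \ref{sec:pre}.

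The problem was solved by Tukia and V\"ais\"al\"a \cite{TV1} for $n=1$ and by Bonk and Kleiner \cite{BK} for $n=2$. In particular, every Ahlfors $2$-regular LLC $2$-sphere is a quasisphere. See \cite{Ra,Nt} for later work in dimension two and \cite{DPT} for a survey.

In higher dimensions these conditions do not suffice. Semmes \cite{Se1} built a counterexample from Bing's double, and Heinonen and Wu \cite{HW} built counterexamples from the Whitehead continuum. Pankka and Vellis \cite{PV} showed that a counterexample can be smooth off a single point. On the other hand, long Antoine necklaces yield quasispheres \cite{HR}. Pankka and Wu \cite{PW} studied systematically the \emph{Semmes spaces} defined by nested handlebodies. They found a necessary condition for parametrization, in terms of the growth and the circulation of the handlebodies. They also found a sufficient condition, which presupposes a suitably rigid realization of the handlebodies in $\R^3$. The two conditions are far apart.

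The negative results above have a common source, which goes back to Freedman and Skora \cite{FS}: every disc spanning a certain loop has to cross too many small handlebodies. We formulate the absence of this phenomenon as an intrinsic condition, and prove that in dimension three it yields a parametrization.

Let $X$ be Ahlfors $n$-regular. A \emph{singular disc} is a continuous map $\phi\colon\B^2\to X$ of the closed unit disc. For a Borel function $\rho\ge0$ put
\[
\int_\phi\rho=\int_X\rho(x)\,\#\phi^{-1}(x)\,\mathrm d\haus^2(x).
\]
The \emph{conformal modulus} $\Mod\cD$ of a family $\cD$ of singular discs is the infimum of $\int_X\rho^{n/2}\,\mathrm d\haus^n$ over all $\rho$ with $\int_\phi\rho\ge1$ for every $\phi\in\cD$. Given a loop $\gamma\colon\S^1\to X$, let $\cD(\gamma,s,B)$ be the family of singular discs $\phi\colon\B^2\to B$ with $d(\phi,\gamma)\le s$ on $\S^1$. We say that $X$ is \emph{disc Loewner} if there are $C_0\ge1$ and $\psi\colon[1,\infty)\to(0,\infty)$ such that
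\begin{equation}\label{eq:DL}
\Mod\cD\big(\gamma,\,r/t,\,B(x,C_0r)\big)\ge\psi(t)
\end{equation}
for all $x\in X$, $0<r\le\diam X/C_0$, $t\ge1$, and all $tr$-Lipschitz loops $\gamma$ in $B(x,r)$. The Loewner condition of \cite{HK} says that a space is connected by many paths; \eqref{eq:DL} says that it is simply connected by many discs.

We consider spheres that are almost smooth in a scale invariant sense. We say that $X$ has \emph{bounded geometry off} a compact set $E$ if $X\setminus E$ has a triangulation by uniformly bilipschitz simplices whose sizes are comparable to their distances from $E$; see \eqref{eq:W}.

\begin{thm}\label{thm:main}
Let $X$ be an Ahlfors $3$-regular and linearly locally contractible metric $3$-sphere that has bounded geometry off a uniformly disconnected compact set $E$. Then there is a quasiconformal homeomorphism $X\to\S^3$ if and only if $X$ is disc Loewner.

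In that case the homeomorphism can be chosen locally bilipschitz off $E$, and quasisymmetric with a distortion function depending only on $C_0$, $\psi$, and the constants in the hypotheses.
\end{thm}

No self-similarity is assumed, and \eqref{eq:DL} does not refer to $E$. The hypotheses hold for Semmes's example and for the self-similar Semmes spheres below. They also hold for the three-dimensional example of \cite{PV}, if the planted pieces approach the singular point geometrically and one point of each innermost tube is added to $E$.

For self-similar spaces the criterion becomes topological. Let $A\subset\S^3$ be a smooth handlebody. Let $\varphi_1,\dots,\varphi_p\colon A\to\interior A$ be orientation preserving smooth embeddings with disjoint images, each contractible in $A$. For a word $w$ in $1,\dots,p$, let $\varphi_w$ be the corresponding composition. Let $\S^3/G$ be obtained by collapsing the components of $\bigcap_k\bigcup_{|w|=k}\varphi_w(A)$. Fix a complete system of meridians and a core of $A$. If each meridian is spanned by an embedded disc in $A$, let $n_w$ be the number of times these discs meet the core of $\varphi_w(A)$. Put
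\[
\cE_k=\inf\sum_{|w|=k}n_w^3,
\]
the infimum being taken over all convex combinations of such vectors $(n_w)$.

\begin{thm}\label{thm:semmes}
There is an absolute constant $\eps_0>0$ with the following property. Suppose $\S^3/G$ is a topological $3$-sphere, and give it a Semmes metric with scaling constant $\lambda<p^{-1/3}$. Then the following are equivalent:
\begin{itemize}
\item[(a)] $\S^3/G$ is a quasisphere;
\item[(b)] $\cE_k<\eps_0$ for some $k\ge1$;
\item[(c)] $\sum_k\cE_k<\infty$.
\end{itemize}
If $A$ is a solid torus, then $\eps_0$ may be replaced by $1$.
\end{thm}

Suppose, for example, that the discs must meet the cores of stage $k$ at least $c\omega^k$ times in total. H\"older's inequality gives $\cE_k\ge c^3(\omega^3/p^2)^k$, so there is no parametrization if $\omega^3\ge p^2$. The strict inequality is the obstruction of \cite{PW}. Conversely, suppose that $A$ is a solid torus and that some convex combination of discs meets each of the $p$ first cores at most $\omega/p$ times. Then $\cE_1\le\omega^3/p^2$, and $\S^3/G$ is a quasisphere if $\omega^3<p^2$.

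The sufficiency in Theorem \ref{thm:main} is proved in three steps. We first surround $E$ by nested handlebodies with finitely many types of shells, using an argument of McMillan \cite{Mc}. Next, duality and the Meeks--Yau version of Dehn's lemma \cite{MY} turn \eqref{eq:DL} into summability of the analogues of $\cE_k$. Finally, we embed the handlebodies in $\R^3$ with handles of a very large conformal length $\Lambda$. A small value of $\cE_k$ allows the descendants to run side by side through such a handle while using only half of their own length $\Lambda$. Their knotting and linking costs a length that does not depend on $\Lambda$, and the other half pays for it.

Moduli of tubes were related to crossing numbers by Freedman and He \cite{FH}. Criteria in which a discrete energy has to become small at one finite stage occur in the work of Carrasco Piaggio \cite{CP} on conformal dimension and of D.~Thurston \cite{Th} on rational maps; Theorem \ref{thm:semmes} is in the same spirit.

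The necessity of \eqref{eq:DL} holds for all Ahlfors $n$-regular spheres, $n\ge3$. Our proof of sufficiency uses that small neighborhoods of $E$ have one-dimensional cores. It does not cover arbitrary singular sets or dimensions $n\ge4$, and we leave these cases open.

Section \ref{sec:def} constructs the handlebodies and introduces their crossing energy. Section \ref{sec:mod} contains the modulus estimates, and Section \ref{sec:tubes} the embeddings with long handles. The parametrization is assembled in Section \ref{sec:par}, and the two theorems are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

We fix the metric terminology and then state the results on $3$-manifolds that we use.

\subsection{Metric notions}
We normalize $\diam X=1$. The space $X$ is \emph{Ahlfors $n$-regular} if $\haus^n(B(x,r))$ is comparable to $r^n$ for $r\le1$. It is \emph{LLC} if each ball $B(x,r)$ with $r<1/C$ is contractible in $B(x,Cr)$. In that case nearby points $x,y$ are joined by a path of diameter at most a constant times $d(x,y)$. A set $E$ is \emph{uniformly disconnected} if every finite sequence in $E$ with steps at most $r$ has diameter at most $Cr$.

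An \emph{$(L,r)$-quasisimilarity} is a map that multiplies all distances by factors between $r/L$ and $Lr$. A homeomorphism $f$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if $d(x,y)\le t\,d(x,z)$ implies $d(fx,fy)\le\eta(t)\,d(fx,fz)$. For connected doubling spaces it suffices to verify this for $t=1$ \cite[Theorem 10.19]{He}.

A metric $3$-sphere $X$ has \emph{bounded geometry off} a nonempty compact set $E$ if $X\setminus E$ has a triangulation with at most $L$ edges at each vertex such that
\begin{equation}\label{eq:W}
\frac1L\min\{d_T(x,y),1\}\le\min\Big\{\frac{d(x,y)}{\dist(x,E)},1\Big\}\le L\min\{d_T(x,y),1\}
\end{equation}
for $x,y\in X\setminus E$. Here $d_T$ is the path metric in which all simplices are regular with side $1$. It follows that $\dist(\cdot,E)$ is comparable, on each simplex, to the diameter of the simplex.

\subsection{Three-manifolds}
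All submanifolds and graphs below are tame. We pass between the topological, piecewise linear and smooth categories by Moise's theorems \cite{Mo}. We also use Dehn's lemma, the loop theorem, and Alexander's theorem that a tame $2$-sphere in $\S^3$ bounds two balls \cite{Hem,Mo}.

\begin{thm}[Meeks--Yau \cite{MY}]\label{thm:MY}
Let $N$ be a compact Riemannian $3$-manifold with strictly convex boundary. Let $\mu\subset\partial N$ be a smooth simple closed curve that is null-homotopic in $N$. Among the Lipschitz discs spanning $\mu$ there is one of least area, and it is properly embedded.
\end{thm}

The next statement is the relative Lipschitz Hauptvermutung \cite{Tu,TV2}, combined with the existence of bilipschitz collars \cite{LV}.

\begin{thm}\label{thm:LIP}
If a homeomorphism between compact Lipschitz $3$-manifolds is bilipschitz on the boundary, then there is a bilipschitz homeomorphism with the same boundary values.
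\end{thm}

\section{Defining sequences and crossing energy}\label{sec:def}

In this section $X$ is an oriented, Ahlfors $3$-regular, LLC $3$-sphere. We replace the singular set by a tree of handlebodies and attach numerical invariants to the tree.

\subsection{Regular defining sequences}
For each $g\ge0$ fix a smooth handlebody $A_g\subset\R^3$ of genus $g$, a closed collar $O_g$ of its boundary, and $g$ disjoint discs that cut it into a ball. The boundaries of these discs are the \emph{meridians}. Fix also a polygonal core $\Gamma_g\subset\interior O_g$, which is a wedge of $g$ circles dual to the discs.

Let $\cX_0=\{X\}$, and let $\cX_1,\cX_2,\dots$ be finite families, each consisting of disjoint handlebodies in $X$. Assume that each member of $\cX_{k+1}$ lies in the interior of a member of $\cX_k$, and that each member of $\cX_k$ contains a member of $\cX_{k+1}$. Assume also that each $H\ne X$ has a \emph{marking}, that is, an orientation preserving homeomorphism $\beta_H\colon A_g\to H$. The marking gives $H$ meridians, a collar $O(H)$, and a core $\Gamma(H)$. For $H\in\cX_k$ write
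\[
\cX_j(H)=\{H'\in\cX_{k+j}:H'\subset H\},\qquad
W_j(H)=H\setminus\bigcup_{H'\in\cX_j(H)}\interior H'.
\]
We call $W_j(H)$ a \emph{shell} and $\bigcap_k\bigcup\cX_k$ the \emph{limit set}.

\begin{defn}
The sequence $(\cX_k)$ is a \emph{regular defining sequence} if there are $\delta\in(0,1)$ and $C\ge1$ such that the following hold, with $r(H)=\delta^k$ for $H\in\cX_k$.
\begin{itemize}
\item[(R1)] If $H\ne X$, then $\diam H\le Cr(H)$, and $\dist(H',X\setminus H)\ge r(H)/C$ for $H'\in\cX_2(H)$.
\item[(R2)] If $H\ne X$, then $\beta_H|O_g$ is a $(C,r(H))$-quasisimilarity, and $O(H)$ misses the members of $\cX_1(H)$.
\item[(R3)] For each $j$ there are a constant $C_j$ and a finite list of compact Lipschitz $3$-manifolds, with bilipschitz parametrizations of their boundary components by surfaces $\partial A_g$. Every $W_j(H)$ is the image of a member of the list under a $(C_j,r(H))$-quasisimilarity that carries these parametrizations to the markings.
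\end{itemize}
\end{defn}

The member of the list in (R3), with the component corresponding to $\partial H$ distinguished, is the \emph{type} of $W_j(H)$. In particular, the genera of the handlebodies are bounded.

\begin{prop}\label{prop:sequence}
If $X$ has bounded geometry off a uniformly disconnected compact set $E$, then $X$ has a regular defining sequence with limit set $E$. Its constants and lists depend only on the constants in the hypotheses.
\end{prop}

The topological part is the following lemma, which is essentially due to McMillan \cite{Mc}.

\begin{lem}\label{lem:McM}
Let $N\subset\S^3$ be a compact irreducible $3$-manifold with boundary. Let $Z\subset\interior N$ be a compact $3$-manifold in which every loop is null-homotopic in $N$. Then $Z$ lies in the interior of a union of disjoint handlebodies in $\interior N$.
\end{lem}

\begin{proof}
Compress $\partial Z$ in $N$ as long as possible. Each compression either attaches a $2$-handle to $Z$ or removes a $1$-handle from it, and both operations preserve the hypothesis on loops. We end with a manifold $Z_*$ whose boundary is incompressible. By the loop theorem the components of $\partial Z_*$ are $\pi_1$-injective in $N$, so they are spheres. By irreducibility, $Z_*$ lies in a union of disjoint balls in $\interior N$.

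Say that a set has property (P) if its union with any finite graph in $\interior N$ lies in the interior of a union of disjoint handlebodies in $\interior N$. A union of disjoint balls has (P), by taking regular neighborhoods. Hence $Z_*$ has (P). We now undo the compressions one at a time. Removing a $2$-handle preserves (P). Suppose that $Z_1$ has (P), that $Z_0$ is $Z_1$ together with a $1$-handle, and that $\Gamma$ is a finite graph. Then $Z_0\cup\Gamma$ collapses to $Z_1\cup\Gamma_1$ for some finite graph $\Gamma_1$. Hence a homeomorphism of $N$ moves $Z_0\cup\Gamma$ into any prescribed neighborhood of $Z_1\cup\Gamma_1$. Thus $Z_0$ has (P), and by induction so does $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sequence}]
\emph{Step 1: neighborhoods of $E$.}
Since $X$ is connected and $E$ is uniformly disconnected, there is a point $x_\infty$ with $\dist(x_\infty,E)\ge1/C$. For small $r$, take the union of the simplices that meet $\{\dist(\cdot,E)\le r\}$. Form its regular neighborhood in the second barycentric subdivision, and add $E$. The result is a compact $3$-manifold contained in $\{\dist(\cdot,E)\le Cr\}$. By uniform disconnectedness, its components have diameter at most $Cr$.

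Keep the components that meet $E$. To each of them add those components of its complement that do not contain $x_\infty$. The filled sets still have diameter at most $Cr$. Indeed, a compact set that is contractible in a ball does not separate two points outside that ball, by Borsuk's separation theorem. Any two filled sets are disjoint or nested. Let $\cN(r)$ be the family of the maximal ones.

Each $N\in\cN(r)$ is connected and has connected complement. Hence it is irreducible and has connected boundary. Since $\dist(\partial N,E)\ge r$, the LLC property gives
\begin{equation}\label{eq:N}
B(x,r/C)\subset N\subset B(x,Cr)\qquad\text{for }x\in N\cap E.
\end{equation}
Fix $\delta$ small, and put $\cN_k=\cN(\delta^k)$ and $N_k=\bigcup\cN_k$ for $k\ge1$. By \eqref{eq:N} and LLC, each member of $\cN_{k+1}$ lies in the interior of a member of $\cN_k$ and is contractible there.

Let $N\in\cN_k$. By \eqref{eq:W}, \eqref{eq:N} and Ahlfors regularity, the complex $N\setminus\interior N_{k+j}$ has at most $C_j$ simplices. The metric $d$ on it is comparable to $\delta^k$ times its polyhedral path metric, with a constant depending on $j$. The same holds for $X\setminus\interior N_j$, with $k=0$.

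\emph{Step 2: handlebodies.}
For $N\in\cN_k$ put $Z=N\cap N_{k+1}$ and $Z'=N\cap N_{k+2}$. The oriented triples of complexes
\[
(N\setminus\interior Z',\ Z\setminus\interior Z',\ \partial N)
\]
fall into finitely many isomorphism classes, even if we let $X$ vary with the constants fixed. Choose one $N$ in each class and apply Lemma \ref{lem:McM} to it. Discard the handlebodies that miss $Z$. Give the others piecewise smooth markings whose collars miss $Z$.

Let $N^*$ belong to the same class, and let $H$ be one of the handlebodies in $N$. The isomorphism carries $Y=H\setminus\interior Z'$ to a manifold in $N^*$. Adding the adjoining members of $\cN_{k^*+2}$, where $N^*\in\cN_{k^*}$, we get a manifold $H^*$. Each component of $Z'\cap H$ is contractible in $Z\cap H$, and the same is true in $H^*$. Van Kampen's theorem therefore identifies both $\pi_1(H)$ and $\pi_1(H^*)$ with the quotient of $\pi_1(Y)$ by the fundamental groups of the inner boundary components of $Y$. So the images of the meridians of $H$ are null-homotopic in $H^*$. By Dehn's lemma they bound disjoint discs, and by Alexander's theorem these discs cut $H^*$ into a ball. Thus $H^*$ is a handlebody, and the transferred parametrization of the collar extends to a marking.

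Let $\cX_k$ consist of the handlebodies obtained in the members of $\cN_k$. Then $N_{k+1}\subset\interior\bigcup\cX_k$ and $\bigcup\cX_k\subset\interior N_k$, so the limit set is $E$. If $\delta$ is small, \eqref{eq:N} gives (R1). For $H\subset N\in\cN_k$, the marked shell $W_j(H)$ is determined by the filtered complex $N\setminus\interior N_{k+j+2}$ and by the isomorphisms chosen above. There are finitely many possibilities for these, and likewise for $H=X$. Together with Step 1 this gives (R2) and (R3).
\end{proof}

\subsection{Crossing energy}
Fix a regular defining sequence, a handlebody $H\ne X$ in it, and $j\ge1$. Write $\cX_j(H)=\{H_1,H_2,\dots\}$. A \emph{disc system} in $H$ consists of one properly embedded disc for each meridian of $H$, bounded by that meridian and transverse to the cores $\Gamma(H_i)$. The discs may intersect each other. The \emph{crossing vector} of the system is $(n_i)$, where $n_i$ is the total number of intersections of the discs with $\Gamma(H_i)$. The \emph{crossing energy} is
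\[
\cE_j(H)=\inf\Big\{\sum_i n_i^3:\ (n_i)\text{ is a convex combination of crossing vectors}\Big\}.
\]
It vanishes if $H$ is a ball. It depends only on the type of $W_j(H)$, since a homeomorphism of marked shells extends over the handlebodies $H_i$ by means of the markings.

A convex combination can be realized by disjoint discs.

\begin{lem}\label{lem:disjoint}
Suppose $\cE_j(H)<\eps$. Then there are an integer $M\ge1$, numbers $n_i>0$, and a family of pairwise disjoint properly embedded discs in $H$, consisting of $M$ discs with boundaries parallel to each meridian, such that
\begin{itemize}
\item[(i)] $\Gamma(H_i)$ meets the union of the discs in at most $2Mn_i$ points;
\item[(ii)] $\sum_i n_i^2\,\#(D\cap\Gamma(H_i))\le2\eps$ for each disc $D$ of the family.
\end{itemize}
\end{lem}

\begin{proof}
Choose a rational convex combination with denominator $2M$, and positive upper bounds $n_i$ for its entries, such that $\sum n_i^3<\eps$. We obtain $2M$ disc systems, which together meet $\Gamma(H_i)$ at most $2Mn_i$ times. Move the boundaries of the discs to disjoint parallel curves.

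We make the discs disjoint by adding them one at a time. Let $\Sigma$ be a union of disjoint discs and $D$ a further disc. We may assume that $\Sigma$ and $D$ meet transversely, along circles that miss the cores. On each of the two surfaces, such a circle has an inner side, on which it bounds a disc, and an outer side. Cut along all the circles. Join the outer side in $\Sigma$ to the inner side in $D$, and the outer side in $D$ to the inner side in $\Sigma$. After rounding the corners, we have an embedded surface with the same boundary and the same intersections with the cores.

Each of the pieces into which we cut is planar and has exactly one outer boundary circle. This circle either lies on $\partial H$ or is glued to an inner circle of exactly one piece. A component of the new surface that meets $\partial H$ is therefore a rooted tree of planar pieces, and so it is a disc. We discard the other components. In this way all the discs become disjoint, and (i) holds.

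Now fix a meridian. By (i), the average of the sum in (ii) over the $2M$ discs belonging to this meridian is at most $\sum n_i^3<\eps$. At least $M$ of these discs satisfy (ii), and we keep $M$ such discs.
\end{proof}

\section{Modulus estimates}\label{sec:mod}

We show that quasispheres are disc Loewner, and that the disc Loewner condition forces the crossing energy to decay.

\subsection{Modulus lower bound in a quasisphere}
The following proof uses a covering argument of the kind found in \cite{Ty}.

\begin{prop}\label{prop:nec}
For $n\ge3$, every Ahlfors $n$-regular quasisphere of dimension $n$ is disc Loewner.
\end{prop}

\begin{proof}
Let $f\colon X\to\S^n$ be $\eta$-quasisymmetric. Let $C_0$ be large in terms of $\eta$, and let $x,r,t,\gamma$ be as in \eqref{eq:DL}. After composing with a stereographic projection and a similarity, we may assume that $f(x)=0$ and $\sup_{B(x,r)}|f|=1$. Then $f^{-1}$ is uniformly quasisymmetric on $B^n(0,4)$ and maps this ball into $B(x,C_0r)$. Constants below may depend on $t$, $\eta$, $n$ and the regularity constant.

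There is a constant $s\in(0,1/2)$ such that $d(f^{-1}a,f^{-1}b)\le r/t$ whenever $a,b\in B^n(0,3)$ and $|a-b|\le2s$. The loop $f\circ\gamma$ has a controlled modulus of continuity, so it is within $s$ of a polygonal loop with at most $C$ edges. Coning, we get a piecewise linear map $\Delta\colon\B^2\to B^n(0,3/2)$ made of at most $C$ triangles, which we may take nondegenerate. For $|y|<s$ the singular disc $\phi_y=f^{-1}\circ(\Delta+y)$ belongs to the family in \eqref{eq:DL}. It suffices to prove, for each triangle $\tau$ of $\Delta$ and each Borel function $\rho\ge0$, that
\begin{equation}\label{eq:avg}
\int_{|y|<s}\int_{f^{-1}(\tau+y)}\rho\,\mathrm d\haus^2\,\mathrm dy\le C\|\rho\|_{L^{n/2}(X)}.
\end{equation}
By the Vitali--Carath\'eodory theorem and monotone convergence, we may assume that $\rho$ is continuous.

Take a maximal $\epsilon$-separated set in $X$. Let $B_i=B(x_i,\epsilon)$ be those balls about its points that meet $f^{-1}(B^n(0,2))$, and put $d_i=\diam f(B_i)$. By quasisymmetry, the disjoint sets $f(B(x_i,\epsilon/2))$ contain balls of radius $d_i/C$. Hence $\sum d_i^n\le C$ for small $\epsilon$. The set of those $y\in B^n(0,s)$ for which $\tau+y$ meets $f(B_i)$ has measure at most $Cd_i^{n-2}$. By the definition of $\haus^2$ and Fatou's lemma, the left side of \eqref{eq:avg} is at most
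\[
C\liminf_{\epsilon\to0}\sum_i\rho(x_i)\epsilon^2d_i^{n-2}
\le C\liminf_{\epsilon\to0}\Big(\sum_i\rho(x_i)^{n/2}\epsilon^n\Big)^{2/n}\Big(\sum_id_i^n\Big)^{(n-2)/n}.
\]
Ahlfors regularity now gives \eqref{eq:avg}.
\end{proof}

\subsection{Decay of the crossing energy}
Let $X$ again be an Ahlfors $3$-regular LLC $3$-sphere with a regular defining sequence.

\begin{prop}\label{prop:decay}
If $X$ is disc Loewner, then there are $j_0$ and $C$ such that
\[
\sum_{j>j_0}\cE_j(H)\le C\qquad\text{for every }H\in\cX_k,\ k\ge1.
\]
\end{prop}

Two lemmas take us from the area of a singular disc to the crossing vector of an embedded one. A singular disc is \emph{transverse} to a graph if the preimage of the graph is finite, and a neighborhood of each of its points is mapped homeomorphically onto a small disc across an edge. Fix $c>0$ such that $\Gamma_g+y\subset\interior O_g$ for $|y|\le c$ and for all genera $g$ that occur. Each such translate can be moved back to $\Gamma_g$ by a diffeomorphism supported in $\interior O_g$.

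\begin{lem}\label{lem:transverse}
Let $\phi$ be a singular disc whose boundary misses $O(H)$, and suppose that $a=r(H)^{-2}\int_\phi\chi_{O(H)}$ is finite. Then $\phi$ can be changed on $\phi^{-1}(\interior O(H))$, keeping the values in $O(H)$, so that it is transverse to $\Gamma(H)$ and $\#\phi^{-1}(\Gamma(H))\le Ca$.
\end{lem}

\begin{proof}
We first recall a classical fact on plane maps; cf.\ \cite{RR}. Let $h$ be a continuous map from an open plane set to $\mathbb C$. Then there are only countably many values $h(z)$ such that $z$ is isolated in its fiber and the local degree $k$ at $z$ satisfies $|k|\ge2$. To see this, take a closed rational disc $U$ containing $z$ in its interior and no other point of the fiber. On $U$ we have $h-h(z)=u^{|k|}$, where $u$ is continuous and has local degree $\pm1$ at $z$. Hence every other value near $h(z)$ is taken at least twice in $U$. So $h(z)$ is an isolated point of the set of values taken at most once in $U$. There are countably many discs $U$, and a plane set has countably many isolated points.

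Use $\beta_H$ as a chart on $O(H)$. For an edge $e$ of $\Gamma_g$, let $\pi_e$ be the orthogonal projection along $e$, and put $h_e=\pi_e\circ\phi$ on $\phi^{-1}(\interior O_g)$. By (R2) and Eilenberg's inequality \cite[2.10.25]{Fe},
\[
\int_{|y|<c}\#h_e^{-1}(\pi_e(e+y))\,\mathrm dy\le Ca.
\]
The image of $\phi$ in $O_g$ has volume zero. We can therefore choose $y$ so that $\phi$ misses the vertices of $\Gamma_g+y$, the fibers above have at most $Ca$ points in total, and the local degree at each of these points is $0$ or $\pm1$. A small circle about a point of $\phi^{-1}(e+y)$ is mapped into a small ball, where it winds at most once around $e+y$. Refill the circle in this ball by a disc that misses $e+y$ or crosses it transversely once. Finally, move $\Gamma_g+y$ back to $\Gamma_g$.
\end{proof}

\begin{lem}\label{lem:dehn}
Let $\cX_j(H)=\{H_1,H_2,\dots\}$ and $w_i>0$. Let $\phi$ be a singular disc in $H$ that spans a meridian $\mu$ and is transverse to the cores $\Gamma(H_i)$. Then
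\[
\inf_D\sum_iw_i\,\#(D\cap\Gamma(H_i))\le C\sum_iw_i\,\#\phi^{-1}(\Gamma(H_i)),
\]
where $D$ ranges over the properly embedded transverse discs with boundary $\mu$. The constant depends only on the bound for the genera.
\end{lem}

\begin{proof}
Give $H$ a smooth structure in which $\mu$ and the markings of the $H_i$ are smooth. The disc $\phi$ meets a thin regular neighborhood of $\Gamma(H_i)$ in cross-sectional discs. Slide these along the core, and expand the neighborhood to all of $H_i$. We may thus assume that $\phi$ is smooth and meets $H_i$ in $\#\phi^{-1}(\Gamma(H_i))$ nearly parallel copies of the standard meridian discs.

Choose a Riemannian metric on $H$ with strictly convex boundary which, in the chart $\beta_{H_i}$, equals $w_i$ times the Euclidean metric tensor on $H_i$. Multiply it by a smooth function with values in $[\epsilon,1]$ that equals $1$ on $\bigcup H_i$ and equals $\epsilon$ outside the $\epsilon$-neighborhood of this set. As $\epsilon\to0$, the area of $\phi$ is at most
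\[
C\sum_iw_i\,\#\phi^{-1}(\Gamma(H_i))+o(1).
\]
By Theorem \ref{thm:MY}, an embedded disc $D$ with boundary $\mu$ has no larger area.

In the chart $\beta_{H_i}$, the mean over $|y|<c$ of the number of intersections of $D$ with the translate of the core by $y$ is at most $Cw_i^{-1}\operatorname{area}(D\cap H_i)$. Almost every translate is transverse to $D$. For each $i$, choose a transverse translate that satisfies this bound, and move it back to the core within $H_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
By (R1) we can fix $j_0\ge2$ so that each $H'\in\cX_{j_0}(H)$ lies in a ball $B(x,R)$ with $R$ comparable to $r(H')$, $R\le1/C_0$, and $B(x,C_0R)\subset H$. Let $J$ be a finite set of integers $j>j_0$ with $\cE_j(H)>0$, and put $S=\sum_{j\in J}\cE_j(H)$. We have to bound $S$.

For $j\in J$, separate the convex hull of the crossing vectors from the open $\ell^3$-ball of radius $\cE_j(H)^{1/3}$. Since crossing vectors are nonnegative, we obtain positive weights $w^j$ on $\cX_j(H)$ such that
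\begin{equation}\label{eq:dual}
\|w^j\|_{3/2}\le2\,\cE_j(H)^{2/3},\qquad\langle w^j,n\rangle\ge\cE_j(H)\quad\text{for every crossing vector }n.
\end{equation}
Define
\[
\rho=\sum_{j\in J}\ \sum_{K\in\cX_j(H)}w^j(K)\,r(K)^{-2}\chi_{O(K)}.
\]
The collars $O(K)$ are disjoint, also when they belong to different levels, and $\haus^3(O(K))\le Cr(K)^3$. Hence $\|\rho\|_{L^{3/2}}\le CS^{2/3}$.

Let $\mu$ be a meridian of $H$. It is null-homotopic in $H$. So, in $\pi_1(W_{j_0}(H))$, it is a product of conjugates of meridians of members of $\cX_{j_0}(H)$ and of their inverses. By (R3), the number of factors can be taken at most $C$. Thus $\mu$ is the outer boundary of a singular disc with at most $C$ holes in $W_{j_0}(H)$, the holes being bounded by such meridians.

Consider one hole, bounded by a meridian of $H'\in\cX_{j_0}(H)$. Push this meridian to a standard $Cr(H')$-Lipschitz loop $\gamma$ in the middle of $O(H')$. By LLC and (R2), every loop within $r(H')/C$ of $\gamma$ lies in $O(H')$ and is homotopic to $\gamma$ there. Apply \eqref{eq:DL} in the ball $B(x,R)$, with a fixed large $t$. It gives a singular disc $\phi'$ in $H$ whose boundary is such a loop, with $\int_{\phi'}\rho\le C\|\rho\|_{L^{3/2}}$. The function $\rho$ vanishes on $W_{j_0}(H)$ and on $O(H')$. Filling all the holes in this way, we obtain a singular disc $\phi_\mu$ in $H$ that spans $\mu$ and satisfies $\int_{\phi_\mu}\rho\le CS^{2/3}$.

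After applying Lemma \ref{lem:transverse} in each collar $O(K)$, we have
\[
\sum_\mu\sum_{j\in J}\ \sum_{K\in\cX_j(H)}w^j(K)\,\#\phi_\mu^{-1}(\Gamma(K))\le CS^{2/3}.
\]
For each $j$ separately, Lemma \ref{lem:dehn} and \eqref{eq:dual} show that the terms with this index add up to at least $\cE_j(H)/C$. Hence $S\le CS^{2/3}$, and $S$ is bounded.
\end{proof}

\section{Handlebodies with long handles}\label{sec:tubes}

We define a compact class of embeddings of handlebodies in $\R^3$. We then show that small crossing energy allows us to pass from a handlebody to its descendants without leaving this class. All similarities in this section preserve orientation.

\subsection{Tubular maps}
Fix a smooth function $\chi\ge0$ on $\R$ that is supported in $(-3/4,3/4)$, equals $1$ on $[-1/4,1/4]$, and has integer translates summing to $1$. Similarities $S_0,\dots,S_\Lambda$ of $\R^3$ define a map
\[
\Phi(x)=\sum_{q=0}^\Lambda\chi(x_3-q)\,S_q(x-qe_3),\qquad x\in\B^2\times[0,\Lambda].
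\]
We call $\Phi$ a \emph{$\kappa$-chain} if $|S_q^{-1}S_{q+1}(x)-x-e_3|\le\kappa$ for $|x|\le1$ and all $q$. For fixed $b$ and small $\kappa$, the map $x\mapsto S_q^{-1}\Phi(x+qe_3)$ is then within $C(b)\kappa$ of the identity in the $C^2$-norm on $\{|x_3|\le b\}$. Fix an absolute constant $\kappa_0$ so small that every $\kappa_0$-chain is an orientation preserving immersion with
\begin{equation}\label{eq:regular}
\|D\Phi\|\,\|(D\Phi)^{-1}\|\le2,\qquad\|D^2\Phi\|\le\|D\Phi\|.
\end{equation}

Let $\theta>0$ be a small absolute constant, to be fixed in Lemma \ref{lem:sampling}. Let $P_g$ be a cube with $2g$ unit discs on its top face, whose centers are at least $4/\theta$ apart. Attach $g$ handles $\B^2\times[0,\Lambda]$ to these discs by isometries, so as to get an oriented flat manifold with corners $A_{g,\Lambda}$. Identify $A_g$ with $A_{g,1}$ by an orientation preserving bilipschitz map that respects the meridians and the isotopy class of the core. Stretching the handles then identifies $A_g$ with every $A_{g,\Lambda}$.

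A smooth map $F\colon A_{g,\Lambda}\to\R^3$ is \emph{tubular} if it is a similarity on $P_g$, a $\kappa_0$-chain on each handle, and injective in the interior. It is \emph{normalized} if it is the identity on $P_g$. A tubular map is a similarity on each of the following \emph{rigid zones}:
\begin{itemize}
\item the slabs $\B^2\times[q-\frac14,q+\frac14]$, $0<q<\Lambda$, in the handles;
\item the union of $P_g$ with the end slabs of length $\frac14$ of all the handles.
\end{itemize}
For fixed $g$ and $\Lambda$, the normalized tubular maps form a compact set in the $C^1$-topology. Indeed, the similarities $S_q$ range over a compact set, and injectivity in the interior passes to limits that are local diffeomorphisms.

\subsection{From framed graphs to tubular maps}
Let $Y=\interior A_{g,\Lambda}$, and let $F$ be a tubular map. We also allow $Y=\R^3$ with $F$ the identity; in that case $Y$ is a single rigid zone.

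A \emph{framed rose} of genus $g'$ in $Y$ consists of a copy of $P_{g'}$, embedded by a similarity of some ratio $s$, and $g'$ disjoint smooth arcs with unit normal fields. The arcs are attached to the cube in the same way as the axes of the handles of $A_{g',\Lambda}$, with the field $e_1$, are attached to $P_{g'}$. A smooth embedding of $A_{g',\Lambda}$ that is a similarity near $P_{g'}$ determines a framed rose, and every orientation preserving embedding is isotopic to one of this kind. By uniqueness of tubular neighborhoods, two systems of disjoint embeddings with isotopic framed roses are ambient isotopic.

Consider finitely many disjoint framed roses. Parametrize each arc $\gamma$ by arc length, and let $\nu$ be its normal field. A \emph{clearance} is a function $\sigma$ with values in $(0,1]$ that is $1$-Lipschitz on each arc and satisfies the following conditions, where $B(t)$ is the open ball of radius $\sigma(t)$ about $\gamma(t)$.
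\begin{itemize}
\item[(C1)] $|\gamma''|\le1/\sigma$ and $|\nu'|\le1/\sigma$.
\item[(C2)] $B(t)$ is a Euclidean ball in $Y$ and meets no other arc. If $\gamma(t')\in B(t)$, then $|t-t'|\le2|\gamma(t)-\gamma(t')|$.
\item[(C3)] On its two end segments of length $2s/\theta$, the arc is straight, $\nu$ is constant, and $\sigma=s/\theta$. The balls $B(t)$ along these segments lie in one rigid zone together with the cube. A ball $B(t)$ meets no cube, except that it may meet the cube of its own rose if $t$ is within $s/\theta$ of an endpoint.
\end{itemize}
The \emph{cost} of an arc is $\int\mathrm dt/\sigma(t)$.

Suppose the cubes lie in the interiors of rigid zones. Then a clearance exists after an isotopy near the cubes. Shrink each cube, and let the arcs leave it along straight segments of length $4s/\theta$ with nothing else nearby. Let $\sigma$ decrease along these segments from $s/\theta$ to a small constant, and keep it constant on the rest of the arcs.

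\begin{lem}\label{lem:sampling}
If $\theta$ is a sufficiently small absolute constant, the following holds. Suppose that disjoint framed roses of genera $g_i$ in $Y$ have a clearance for which every arc costs at most $\theta\Lambda$. Then there are tubular embeddings $F_i\colon A_{g_i,\Lambda}\to F(Y)$ with disjoint images such that the framed roses of the maps $F^{-1}\circ F_i$ are isotopic, as a system, to the given ones.
\end{lem}

\begin{proof}
All constants in this proof are absolute. Lowering $\sigma$ near the midpoint of each arc preserves (C1)--(C3), so we may assume that each cost is exactly $\theta\Lambda$. Divide an arc $\gamma$ by points $t_0<\dots<t_\Lambda$ into parts of cost $\theta$. Write $x_q=\gamma(t_q)$ and $\sigma_q=\sigma(t_q)$. Let $S_q$ be the similarity such that
\[
S_q(0)=F(x_q),\qquad DS_q\,e_3=\theta\sigma_q\,DF(x_q)\gamma'(t_q),
\]
and $DS_q\,e_1$ points along the component of $DF(x_q)\nu(t_q)$ normal to $DS_q\,e_3$. Let $\Phi$ be the map defined by these similarities.

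We have $t_{q+1}-t_q=\theta\sigma_q(1+O(\theta))$. Between $t_q$ and $t_{q+1}$, each of $\sigma$, $\gamma'$, $\nu$ and $DF\circ\gamma$ changes by a relative error $O(\theta)$. This follows from the Lipschitz condition, from (C1), and from \eqref{eq:regular} for $F$. Hence $\Phi$ is an $O(\theta)$-chain, and in particular a $\kappa_0$-chain. By (C3), near the two ends $\Phi$ is a straight cylinder that continues the similarity given by $F$ on the cube. Together, the cube and the chains of the $i$th rose define a smooth immersion $F_i$.

We check injectivity and disjointness. By \eqref{eq:regular} and the inverse function theorem, the piece $\Phi(\B^2\times[q-1,q+1])$ lies in $F(B(x_q,C_1\theta\sigma_q))$. Suppose that two such pieces meet, with indices $q,q'$ and $\sigma_q\ge\sigma_{q'}$, possibly on different arcs. Since $F$ is injective on $Y$, the distance from $x_q$ to $x_{q'}$ is at most $2C_1\theta\sigma_q<\sigma_q$. By (C2) the two points lie on the same arc, and $|t_q-t_{q'}|\le4C_1\theta\sigma_q$. Hence $|q-q'|\le b$ for an absolute constant $b$. On the convex set $\B^2\times[q-b-1,q+b+1]$, the map $\Phi$ is $O(\theta)$-close to a similarity in the rescaled $C^1$-norm, so it is injective there. By (C3), the chains meet the images of the cubes only in the attaching discs. Thus the $F_i$ are tubular embeddings with disjoint images in $F(Y)$.

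Finally, the curve $u\mapsto F^{-1}\Phi(0,u)$ passes through the points $x_q$. Between consecutive points it is $O(\theta)$-close to $\gamma$ in the rescaled $C^1$-norm. The normal direction of its framing is $O(\theta)$-close to $\nu$. Linear interpolation, which stays in the balls $B(x_q,C_1\theta\sigma_q)$ and is stationary near the ends, gives the required isotopy.
\end{proof}

\subsection{Passing to the descendants}
Fix $\theta$ as in Lemma \ref{lem:sampling}, and put
\[
\eps_0=\theta^2/640.
\]
Let $H$ be a handlebody of genus $g$ in a regular defining sequence, and let $\cX_j(H)=\{H_i\}$, with genera $g_i$. Embeddings $G_i\colon A_{g_i}\to\interior A_g$ \emph{realize} $W_j(H)$ if there is a homeomorphism $H\to A_g$ that equals $\beta_H^{-1}$ on $\partial H$ and $G_i\circ\beta_{H_i}^{-1}$ on $H_i$. This property is invariant under ambient isotopy of the system $(G_i)$, and it depends only on the type of $W_j(H)$.

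\begin{prop}\label{prop:step}
Suppose $\cE_j(H)<\eps_0$. There are integers $M$ and $\Lambda_0$, depending only on the type of $W_j(H)$, with the following property. Let $\Lambda\ge\Lambda_0$ be a multiple of $M$, and let $F\colon A_{g,\Lambda}\to\R^3$ be tubular. Then there are tubular embeddings
\[
F_i\colon A_{g_i,\Lambda}\to F(\interior A_{g,\Lambda})
\]
with disjoint images such that the maps $F^{-1}\circ F_i$ realize $W_j(H)$.
\end{prop}

\begin{proof}
Take $M$, $n_i$ and the discs from Lemma \ref{lem:disjoint}, with $\eps=\eps_0$. The discs cut $H$ into balls. After an isotopy of the discs near $\partial H$, the map $\beta_H^{-1}|\partial H$ therefore extends to a homeomorphism $H\to A_{g,M}$ that takes the discs to the cross-sections $\B^2\times\{q+\frac12\}$, $0\le q<M$, of the handles. Shrink the images of the $H_i$ toward their cores. This gives a system of framed roses in $A_{g,M}$ that represents a realization of $W_j(H)$. The cubes miss the cross-sections, and the arcs cross them as the cores cross the discs.

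To each crossing point $x$ of the $i$th rose assign the radius $\rho_x=4n_i/\theta$. By Lemma \ref{lem:disjoint}(ii), on each cross-section we have
\[
\sum_x\rho_x^2\le32\eps_0/\theta^2<1/16.
\]
Hence there are disjoint discs $B^2(z_x,\rho_x)\subset\B^2$. Indeed, choose the centers in $B^2(0,1/2)$ in order of decreasing radius; at each step the excluded area is at most $4\pi\sum\rho_x^2<\pi/4$.

By an isotopy, move each crossing point $x$ to $z_x$, and make the arcs vertical, with constant framing, near the cross-sections. Then stretch a thin neighborhood of each cross-section. After this, in a neighborhood of each slab $\B^2\times[q+\frac18,q+\frac78]$, the roses consist of vertical segments over the points $z_x$. We call their parts in the slabs \emph{strands}. Everything else lies in the interiors of the rigid zones. Choose a clearance $\sigma_0$ that equals a small constant $c_0\le\min\rho_x$ on the strands; we take $c_0$ so small that the vertical structure extends a distance $2c_0$ beyond the slabs. None of these choices depends on $\Lambda$ or $F$.

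Now let $\Lambda=\ell M$, and lengthen each slab, together with its strands, by $\ell-1$. We obtain a system of framed roses in $A_{g,\Lambda}$ that again represents a realization of $W_j(H)$. Its cubes still lie in rigid zones. Keep $\sigma=\sigma_0$ off the strands. On the strand through $x$ put
\[
\sigma=\min\{\rho_x,\ c_0+\text{distance to the nearer end of the strand}\}.
\]
Since the discs $B^2(z_x,\rho_x)$ are disjoint, $\sigma$ is a clearance. The strand through $x$ costs at most $\ell/\rho_x+2\log(1/c_0)$. By Lemma \ref{lem:disjoint}(i), an arc of the $i$th rose contains at most $2Mn_i$ strands. Its cost is therefore at most
\[
2Mn_i\cdot\frac{\theta\ell}{4n_i}+L_0=\frac{\theta\Lambda}{2}+L_0,
\]
where $L_0$ does not depend on $\Lambda$. For $\Lambda\ge2L_0/\theta$, Lemma \ref{lem:sampling} applies.
\end{proof}

\section{The parametrization}\label{sec:par}

We can now characterize the quasispheres among all spaces with a regular defining sequence.

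\begin{thm}\label{thm:criterion}
Let $X$ be an Ahlfors $3$-regular LLC $3$-sphere with a regular defining sequence. The following are equivalent, where $H$ ranges over the handlebodies of the sequence:
\begin{itemize}
\item[(i)] $X$ is a quasisphere;
\item[(ii)] $X$ is disc Loewner;
\item[(iii)] $\sup_H\sum_{j>j_0}\cE_j(H)<\infty$ for some $j_0$;
\item[(iv)] there is an $m$ such that $\min_{1\le j\le m}\cE_j(H)<\eps_0$ for every $H$.
\end{itemize}
If they hold, there is a quasisymmetric homeomorphism $X\to\S^3$ that is locally bilipschitz off the limit set. Its distortion depends only on $m$, the regularity constant, and the constants and lists of the sequence.
\end{thm}

\begin{proof}
Propositions \ref{prop:nec} and \ref{prop:decay} give (i)$\Rightarrow$(ii)$\Rightarrow$(iii), and (iii) clearly implies (iv). Assume (iv).

Form a tree $\cT$ with root $X$ as follows. Put $j(X)=1$. For $H\ne X$, choose $j(H)\le m$ with $\cE_{j(H)}(H)<\eps_0$. The children of $H\in\cT$ are the members of $\cX_{j(H)}(H)$, and we write $W(H)=W_{j(H)}(H)$. These shells have finitely many types.

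\emph{Step 1: finitely many embeddings.}
Take an orientation preserving homeomorphism $X\to\S^3=\R^3\cup\{\infty\}$ that maps the members of $\cX_1$ into $\R^3$. Choose framed roses for their images, and a clearance. By Lemma \ref{lem:sampling} with $Y=\R^3$, for every large $\Lambda$ there are tubular embeddings $F_H$, $H\in\cX_1$, such that the maps $F_H\circ\beta_H^{-1}$ extend to a homeomorphism $X\to\S^3$. Fix $\Lambda$ so that this holds and so that Proposition \ref{prop:step} applies to all types of $W(H)$, $H\ne X$.

Fix such a type and a normalized tubular map $F$ of the corresponding genus. Let $(F_i)$ be given by Proposition \ref{prop:step}. The same system $(F_i)$ works for every tubular map $F'$ sufficiently $C^1$-close to $F$. Indeed, the images of the $F_i$ then lie in $F'(\interior A_{g,\Lambda})$, and the embeddings $F'^{-1}\circ F_i$ are $C^1$-close, hence ambient isotopic, to $F^{-1}\circ F_i$. By compactness, finitely many systems $(F_i)$ serve for all types and all normalized $F$.

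Let $\cF$ be the finite set of normalizations of the members of these systems and of the maps $F_H$, $H\in\cX_1$. For each $F\in\cF$ and each type of the corresponding genus, select one of the systems. By induction we get a tubular embedding $F_H$ for every $H\in\cT\setminus\{X\}$, each equal to a member of $\cF$ followed by a similarity. Write $\widehat H$ for the image of $F_H$, and put $\widehat X=\S^3$. Up to similarity, there are only finitely many configurations formed by $F_H$ and the embeddings of the children of $H$.

\emph{Step 2: the map.}
By the realization property, there is a homeomorphism
\[
W(H)\to\widehat H\setminus\bigcup_{H'\text{ child of }H}\interior\widehat{H'}
\]
that equals $F_K\circ\beta_K^{-1}$ on each boundary component $\partial K$. By Theorem \ref{thm:LIP} we may take it bilipschitz. We make this choice once for each of the finitely many pairs of a type and a member of $\cF$, and once for the root. Put $s(H)=\diam\widehat H$, $s(X)=1$, and $J(H)=s(H)/r(H)$. By (R3), the map on $W(H)$ is a $(C,J(H))$-quasisimilarity with a uniform constant $C$. Here we use the chordal metric on $\S^3$, which is comparable to the Euclidean metric on the sets $\widehat H$, $H\ne X$.

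The maps on the shells agree on common boundaries. By finiteness, the ratio $s(H')/s(H)$, for a child $H'$ of $H\ne X$, lies in a fixed compact subinterval of $(0,1)$. Also $\delta^m\le r(H')/r(H)\le\delta$. So diameters tend to zero along the branches of $\cT$, both in $X$ and in $\S^3$. The maps on the shells therefore extend to a homeomorphism $f\colon X\to\S^3$ with $f(H)=\widehat H$. Moreover, $J(H')$ is comparable to $J(H)$ when $H'$ is a child of $H$.

\emph{Step 3: distances.}
For $x\ne y$, let $H(x,y)$ be the smallest member of $\cT$ containing both points. We claim that
\begin{equation}\label{eq:dist}
|f(x)-f(y)|\approx J(H)\,d(x,y),\qquad H=H(x,y).
\end{equation}
Suppose first that one of the points, say $x$, lies in a descendant of $H$ of the third generation. The child of $H$ containing $x$ does not contain $y$. So (R1) and the finiteness of the configurations give
\begin{equation}\label{eq:far}
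d(x,y)\approx r(H),\qquad|f(x)-f(y)|\approx s(H),
\end{equation}
and \eqref{eq:dist} follows.

Otherwise both points lie in the union $U$ of the shells of $H$, its children and its grandchildren. We have $U\subset W_{3m}(H)$. By (R3), this last set is uniformly quasiconvex, since it is quasisimilar to one of finitely many compact connected Lipschitz manifolds. It is covered by shells $W(K)$ with $K$ at most $3m$ generations below $H$, and on these $f$ is $CJ(H)$-Lipschitz. This gives the upper bound in \eqref{eq:dist}. Up to similarity, $f(U)$ is also one of finitely many compact connected Lipschitz manifolds. The same argument, applied to $f^{-1}$ on $f(U)$, gives the lower bound. In particular, $f$ is locally bilipschitz off the limit set.

\emph{Step 4: quasisymmetry.}
Let $0<d(x,y)\le d(x,z)$, and put $H=H(x,y)$ and $K=H(x,z)$. Both sets contain $x$, so they are nested. If $H$ is at least three generations below $K$, then \eqref{eq:far} for the pair $x,z$ gives
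\[
|f(x)-f(y)|\le Cs(H)\le Cs(K)\le C|f(x)-f(z)|.
\]
If $K$ is at least three generations below $H$, then \eqref{eq:far} for the pair $x,y$ gives
\[
r(H)\le Cd(x,y)\le Cd(x,z)\le Cr(K).
\]
Thus, in all cases but the first, $H$ and $K$ are a bounded number of generations apart. Then $J(H)\approx J(K)$, and \eqref{eq:dist} again gives $|f(x)-f(y)|\le C|f(x)-f(z)|$. Hence $f$ is quasisymmetric. All choices were made in terms of $m$ and the types, which proves the last assertion.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:semmes}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem B.10]{Se2} and \cite[Theorems 5.7 and 4.9]{HK}, the space $X$ is Loewner and every quasiconformal homeomorphism $X\to\S^3$ is quasisymmetric. By Proposition \ref{prop:sequence}, $X$ has a regular defining sequence with limit set $E$, whose constants and lists depend only on the constants in the hypotheses. The bound in Proposition \ref{prop:decay}, and hence $m$, depends only on these and on $C_0$ and $\psi$. The claim now follows from Theorem \ref{thm:criterion}.
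\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semmes}]
We use the following properties of a Semmes metric on $X=\S^3/G$; see \cite{Se1}, \cite[Section 7]{PW} and \cite[Section 2]{PV}. Off the image of the collapsed set, the metric is locally bilipschitz equivalent to the spherical one. Each $\varphi_w$ induces an $(L,\lambda^{|w|})$-quasisimilarity of $A/G$, with $L$ independent of $w$. Under our assumptions, $X$ is Ahlfors $3$-regular and LLC.

Identify $A$ with $A_g$, taking the collar thin enough to miss the sets $\varphi_i(A)$. Let $\cX_{k+1}$ consist of the images $H_w$ in $X$ of the sets $\varphi_w(A)$, $|w|=k$. Each $H_w$ is a compact $3$-manifold in which the images of the meridians are null-homotopic. As in the proof of Proposition \ref{prop:sequence}, it is a handlebody, and the restriction of $\varphi_w$ to the collar extends to a marking. Self-similarity gives (R2) and (R3) with $\delta=\lambda$. It also gives (R1), since by LLC the distance from a descendant to $X\setminus H_w$ is comparable to its distance to $\partial H_w$. The marked shells in $X$ are homeomorphic to those in $\S^3$, so $\cE_j(H_w)=\cE_j$ for all $w$. Theorem \ref{thm:criterion} now gives the equivalence of (a), (b) and (c).

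Suppose finally that $A$ is a solid torus. Let $D$ and $D'$ be meridian discs with crossing vectors $(n_w)_{|w|=k}$ and $(n'_v)_{|v|=l}$. After an isotopy, $D$ meets each $\varphi_w(A)$ in $n_w$ parallel meridian discs. Replace these by parallel copies of $\varphi_w(D')$. The result is an embedded disc with crossing vector $(n_wn'_v)$ at stage $k+l$. This vector is bilinear in $n$ and $n'$, so the operation extends to convex combinations, and
\[
\cE_{k+l}\le\cE_k\,\cE_l.
\]
Hence $\cE_k<1$ for some $k$ implies (b). The converse holds because $\eps_0<1$.
\end{proof}

\end{document}
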